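# Sharp upper bounds for Gaussian density and Perelman's entropy in Kähler geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete non-flat shrinking gradient Kähler–Ricci soliton has Gaussian density at most $2/e$, with equality only for $\mathbb P^1\times\mathbb C^{n-1}$. If the soliton contains a compact $k$-dimensional subvariety, its density is at most that of $\mathbb P^k\times\mathbb C^{n-k}$, again with rigidity. No curvature assumption is made. We prove the same sharp bounds for Perelman's entropy at finite-time singularities of the Kähler–Ricci flow. It follows that the supremum of the $\nu$-entropy over compact Kähler $n$-folds is $\log(2/e)$. This settles the Kähler case of B. Wang's conjecture that no closed manifold has larger $\nu$-entropy than the round sphere.

## 1. Introduction

Cao, Hamilton and Ilmanen [CHI] attached to a Ricci shrinker its Gaussian density $\Theta=e^\nu$. They observed that the entropy of a metric bounds from below the density of every singularity that can form from it, and they computed $\Theta$ in examples. We use this principle in the opposite direction. We determine how large the density of a Kähler singularity can be, and deduce an upper bound for the entropy of every Kähler metric.

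### Conventions

Manifolds are connected, of complex dimension $n\ge1$. For $\omega=ig_{j\bar l}dz^j\wedge d\bar z^l$ put
$$\Delta=g^{j\bar l}\partial_j\partial_{\bar l},\qquad R=\operatorname{tr}_\omega\operatorname{Ric},\qquad dV=\frac{\omega^n}{(2\pi)^nn!}.$$
For real $u$, the quantities $\Delta u$, $R$ and $|\partial u|^2$ are half their Riemannian counterparts.

A *Kähler shrinker* is a complete Kähler manifold $(X,\omega)$ with a real function $f$ such that $\operatorname{Ric}_g+\nabla^2f=g$. Thus $\operatorname{Ric}+i\partial\bar\partial f=\omega$, and $\nabla^{1,0}f$ is holomorphic. We normalize $f$ by $R+|\partial f|^2=f$. The *Gaussian density* is
$$\Theta(X)=\int_Xe^{-f}\,dV .$$
The weighted volume of Sun and Zhang [SZ] is $e^n\Theta$. The product $\mathbb P^k\times\mathbb C^{n-k}$ of the Fubini–Study and flat metrics has density
$$\Theta_k=\frac{(k+1)^k}{k!\,e^k};\qquad \Theta_1=\frac2e,\quad\Theta_2=\frac9{2e^2},\ \dots$$
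This sequence is strictly decreasing, since $\Theta_k/\Theta_{k-1}=(1+1/k)^k/e$.

For compact $(X,\omega)$ put
$$\mu(\omega)=\inf_{\int v^2dV=1}\int_X\big(4|\partial v|^2+Rv^2-v^2\log v^2\big)dV-2n,\qquad \nu(\omega)=\inf_{\tau>0}\mu(\omega/\tau),$$
with $v$ Lipschitz. These are Perelman's $\mu(g,\frac12)$ and $\nu(g)$. Along the flow $\partial_t\omega_t=-\operatorname{Ric}(\omega_t)$, the quantity $\mu(\omega_t/(T-t))$ is nondecreasing [P].

### Previous results

- Every shrinker has $\Theta\le1$ [CHI, CN, Y]. Yokota [Y] proved that non-flat shrinkers have $\Theta\le1-\varepsilon_n$, with a non-explicit $\varepsilon_n>0$. J. Zhang [Z] recently proved an explicit *lower* bound for Kähler shrinkers. Kähler shrinkers are classified for $n\le2$; see [LW].
- Sharp upper bounds are known in the Einstein cases. Extending Berman–Berndtsson [BB], Fujita [F] proved that a Kähler–Einstein Fano $n$-fold has $(-K)^n\le(n+1)^n$, with equality only for $\mathbb P^n$. This says that $\Theta\le\Theta_n$ when $f$ is constant. See [LMZ] for the sharp volume gap under a Ricci lower bound, and the preprint [O] for the sharp gap for klt singularities, which corresponds to Ricci-flat cones.
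- On a fixed Fano manifold, the supremum of $\mu$ over $2\pi c_1$ is an algebraic invariant [DS, HL]. See [HMQWZ] for the algebraic theory for Fano fibrations.
- B. Wang conjectured that the round sphere maximizes $\nu$ among all closed manifolds of the same dimension. Buzano and S. Wang [BW] state the conjecture and prove it in real dimensions 2 and 3. They note that it also holds for Einstein metrics and near the round metric.

### New results

**Theorem A.** *Let $(X,\omega,f)$ be a Kähler shrinker and let $1\le k\le n$. Suppose that*

$(\ast_k)$ *at some critical point of $f$, the form $i\partial\bar\partial f$ has at least $k$ nonpositive eigenvalues.*

*Then $\Theta(X)\le\Theta_k$, with equality if and only if $X$ is holomorphically isometric to $\mathbb P^k\times\mathbb C^{n-k}$.*

*Condition $(\ast_k)$ holds if $X$ contains a compact analytic subset of dimension $k$. Condition $(\ast_1)$ holds if $X$ is not flat. In particular:*

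1. *every non-flat Kähler shrinker has $\Theta\le 2/e$, with equality only for $\mathbb P^1\times\mathbb C^{n-1}$;*
2. *every compact Kähler shrinker has $\Theta\le\Theta_n$, with equality only for $\mathbb P^n$.*

Statement 1 is the optimal form of Yokota's gap theorem for Kähler shrinkers, and its constant is independent of the dimension. Statement 2 extends Fujita's theorem to solitons.

**Theorem B.** *Let $\omega_t$, $0\le t<T<\infty$, be a maximal Kähler–Ricci flow on a compact manifold $X$. Suppose that*
$$[\omega_0]-2\pi Tc_1(X)=[\Phi^*\omega_Y]\tag{S}$$
*for a holomorphic map $\Phi$ from $X$ to a compact Kähler space $(Y,\omega_Y)$. If $\Phi$ has a fibre of dimension $k\ge1$, then*
$$\mu(\omega_0/T)\le\lim_{t\to T}\mu\big(\omega_t/(T-t)\big)\le\log\Theta_k .$$
*The constant is sharp for all $k$ and $n$. Moreover, $\mu(\omega_0/T)=\log\Theta_k$ holds only if $k=n$ and $\omega_0$ is a Fubini–Study metric.*

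No Type I condition is assumed. Hypothesis (S) always holds, with $Y$ normal and $\Phi$ surjective with connected fibres. For multiples of rational classes this follows from the classical rationality and base-point-free theorems. In general it is the transcendental base-point-free theorem in the preprint of Hacon and Xie [HX, Theorem 1.4]: if $\beta$ is a Kähler class and $c_1(K_X)+\beta$ is nef, then $c_1(K_X)+\beta$ is the pullback of a Kähler class by such a map. We use [HX] only in part 2 of the next corollary, and only for classes that are not multiples of rational ones.

**Corollary C.**

1. *If $X$ is Fano and $\omega\in2\pi c_1(X)$, then $\nu(\omega)\le\mu(\omega)\le\log\Theta_n$. The bound is attained only by the Fubini–Study metric on $\mathbb P^n$.*
2. *Every compact Kähler manifold satisfies $\nu(\omega)\le\log(2/e)$, with equality only for the round $\mathbb P^1$. The constant is sharp in every dimension. In particular $\nu(\omega)\le\nu(S^{2n})$, with a definite gap when $n\ge2$.*

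The conjecture for non-Kähler metrics is not addressed here.

### Method

Following Fujita, we use orders of vanishing of pluri-anticanonical sections at a point. We control them by Berndtsson's convexity theorem [B], in the manner of Berndtsson–Lempert [BL], and record leading exponents as in the theory of Okounkov bodies.

This alone gives only $\Theta\le1$, with the exponential distribution on $\mathbb R^n_+$ as the extremal case. The new point is that the relevant distribution is *nondecreasing* in $k$ directions, which costs exactly the factor $\Theta_k$. On a shrinker, the monotonicity comes from $(\ast_k)$. Without symmetry, we obtain it by minimizing over filtrations, as in [HL, BLXZ], and differentiating along a subvariety at a generic point, an idea from [EKL].

## 2. Admissible filtrations

In this section, $\Omega$ is a complex manifold that admits some complete Kähler metric. Let $e^{-\phi}$ be a smooth positive volume form of finite mass on $\Omega$. We regard it as a metric on $-K_\Omega$, and assume that its curvature $\omega=i\partial\bar\partial\phi$ is positive. The metric $\omega$ need not be complete.

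For $m\ge0$, write $|s|$ for the pointwise norm on $-mK_\Omega$. Let $A_m$ be the space of holomorphic sections with $\int|s|^2e^{-\phi}<\infty$. Since $-mK=K+(m+1)(-K)$, the Hörmander–Demailly estimate [D, Theorem VIII.6.1] gives
$$\int|u|^2e^{-\phi}\le\frac1{m+1}\int|\bar\partial u|_\omega^2\,e^{-\phi}\tag{2.1}$$
for every smooth $L^2$ section $u$ orthogonal to $A_m$.

**Lemma 2.1.** *There are finite-dimensional subspaces $E_m\subset A_m$ such that $B_m=\sum|s_j|^2$, summed over an orthonormal basis of $E_m$, satisfies*
$$m^{-n}B_m\,e^{-\phi}\to dV\quad\text{locally uniformly.}\tag{2.2}$$
*If a compact torus acts holomorphically and preserves $e^{-\phi}$, then $E_m$ can be chosen invariant.*

*Proof.* For the full space $A_m$ this is Tian's peak section argument [T], which we recall. The Bergman density at $p$ is $\sup|s(p)|^2/\|s\|^2$. Choose coordinates and a frame at $p$ in which the weight is $|z|^2+O(|z|^3)$. The mean value inequality on $\{|z|\le m^{-1/2}\log m\}$ gives the upper bound. For the lower bound, cut off the constant section on this ball and project it to $A_m$. By (2.1) the correction has norm $O(m^{-\infty})$. It is holomorphic on the half ball, so its value at $p$ is also $O(m^{-\infty})$. These estimates are locally uniform in $p$.

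Now truncate an orthonormal basis of $A_m$, using Dini's theorem on an exhaustion by compact sets. If a torus acts, use a basis of weight vectors. ∎

Fix $m\ge1$. A basis $(s_j)$ of $E_m$ and weights $\lambda_j\ge0$ define a *filtration* $\mathcal F^c=\operatorname{span}\{s_j:\lambda_j\ge c\}$. We call the basis *adapted* to $\mathcal F$. Every filtration has an orthonormal adapted basis. For $p\in\Omega$ put
$$\phi_\lambda=\phi+\frac1m\log\Big(1+\sum_je^{m\lambda_j}|s_j|^2\Big),$$
$$D_p(\lambda)=-\log\min\Big\{\int|G|^2e^{-\phi_\lambda}:G\in\mathcal O(\Omega),\ G(p)=1\Big\}.$$
The minimizer $G$ exists and is unique. We call it the *extremal function*, and we call the probability measure proportional to $|G|^2e^{-\phi_\lambda}$ the *extremal measure*. We use the same terms for the weight $\phi$.

**Lemma 2.2** (Berndtsson). *The function $D_p$ is convex. Its derivative along a line $\lambda(t)$ is the integral of $\partial_t\phi_{\lambda(t)}$ against the extremal measure.*

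*Proof.* Write $\phi_t=\phi_{\lambda(t)}$. Its $t$-derivatives are bounded on $\Omega$. So the spaces of $L^2(e^{-\phi_t})$ holomorphic functions coincide, their inner products vary smoothly, and the extremal function $G=G_t$ is smooth in $t$.

Locally, $m\phi_t$ is the logarithm of $e^{m\phi}$ plus a sum of squared moduli of functions holomorphic in $(\zeta,z)$, where $t=\operatorname{Re}\zeta$. Hence $\phi_t$ is plurisubharmonic in $(\zeta,z)$, and strictly so in $z$. This gives $\ddot\phi\ge|\bar\partial\dot\phi|^2_{i\partial\bar\partial\phi_t}$.

Let $I=\|G\|_t^2$, and let $A^0$ be the space of $L^2$ holomorphic functions vanishing at $p$. Then $G\perp A^0$ and $\dot G\in A^0$, so $I'=-\int\dot\phi|G|^2e^{-\phi_t}$. This is the derivative formula.

Differentiating $G\perp A^0$ shows that $\dot G$ is the projection of $\dot\phi G$ to $A^0$. We therefore have an orthogonal decomposition
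$$\dot\phi G=\dot G-(I'/I)G+u,$$
where $u$ is orthogonal to all $L^2$ holomorphic functions. By (2.1) for $\phi_t$, we have $\|u\|^2\le\int\ddot\phi|G|^2e^{-\phi_t}$. Thus
$$I''=\|\dot\phi G\|^2-2\|\dot G\|^2-\int\ddot\phi|G|^2e^{-\phi_t}\le (I')^2/I,$$
and $-\log I$ is convex. ∎

Call a filtration *$p$-admissible* if $D_p(t\lambda)\le nt+O(1)$ as $t\to+\infty$. Changing the adapted basis changes $\phi_{t\lambda}$ by a function bounded uniformly for $t\ge0$, so this is well defined.

Put $\phi^{(m)}=\phi+\frac1m\log(1+B_m)$, and let $\sigma_m$ be its extremal measure at $p$. We have $\phi^{(m)}\ge\phi$, and $\phi^{(m)}\to\phi$ locally uniformly by (2.2).

**Lemma 2.3.**

(a) *The filtration $\mathcal F^c=\{s:\operatorname{ord}_ps\ge mc\}$ is $p$-admissible.*

(b) *For a fixed basis, the $p$-admissible weights form a convex set.*

(c) *If $(s_j)$ is orthonormal and $\lambda$ is $p$-admissible, then*
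$$\int\psi\,d\sigma_m\le n,\qquad\text{where }\ \psi=\frac{\sum_j\lambda_j|s_j|^2}{1+B_m}\ge0 .$$

*Proof.* (a) Here $m\lambda_j=\operatorname{ord}_ps_j$. So $\phi_{t\lambda}-\phi$ is bounded, independently of $t$, on the coordinate ball $|z|^2\le e^{-t}$ about $p$. The mean value inequality gives $\int|G|^2e^{-\phi_{t\lambda}}\ge ce^{-nt}|G(p)|^2$.

(b) This follows from the convexity of $D_p$.

(c) The integral is the derivative at $t=0$ of the convex function $D_p(t\lambda)$, whose slope at infinity is at most $n$. ∎

We order $\mathbb N^n$ by total degree and then lexicographically. Given coordinates and a frame at $p$, the *leading exponent* of $s\ne0$ is the smallest exponent in its Taylor series. A basis $(s_\alpha)$ with distinct leading exponents $\alpha$ is adapted to the filtration in (a), with weights $|\alpha|/m$.

For $x\in\mathbb R^n_+=[0,\infty)^n$ we write $|x|=\sum x_j$ and $x=(x',x'')\in\mathbb R_+^k\times\mathbb R_+^{n-k}$.

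## 3. The inequality in Theorem A

Let $(X,\omega,f)$ be a Kähler shrinker. We use two standard facts. First, $R\ge0$ [C], so $|\partial f|^2\le f$ and $\nabla f$ is complete. Second, $f$ is proper with quadratic growth, and volume grows at most polynomially [CZ]. Thus Section 2 applies with $\Omega=X$ and $e^{-\phi}=e^{-f}dV$.

Put $\xi=\nabla^{1,0}f$, so that $\nabla f=\xi+\bar\xi$. The divergence of $\xi$ with respect to $e^{-\phi}$ is $\Delta f-|\partial f|^2=n-f$. Integrating gives
$$\int fe^{-f}dV=n\Theta.\tag{3.1}$$

The flow of the Killing field $J\nabla f$ fixes every critical point of $f$. Its closure in the isometry group is therefore a compact torus $\mathbb T$. At a critical point $p$ there are *linear coordinates*, that is, holomorphic coordinates centred at $p$ in which $\mathbb T$ acts diagonally. In them,
$$\xi=\sum_j a_jz_j\partial_j,\qquad\text{and}\qquad f(p)=R(p)=n-\sum_j a_j,$$
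where the $a_j$ are the eigenvalues of $i\partial\bar\partial f$ at $p$. In particular, $f$ is Morse–Bott with even indices.

An *eigensection* is a nonzero holomorphic section $s$ of $-mK_X$ with $\mathcal L_\xi s=\kappa s$ for some real $\kappa$. In the frame $(\partial_1\wedge\dots\wedge\partial_n)^m$, every monomial $z^\alpha$ occurring in $s$ satisfies
$$\kappa=\langle a,\alpha\rangle-m\sum_j a_j.\tag{3.2}$$

**Lemma 3.1.** *Let $s$ be an eigensection, with $m\ge0$, and put $c=n+\kappa/(m+1)$. Then $s\in A_m$. If $\|s\|=1$, then*
$$\int(f-c)^2|s|^2e^{-\phi}\le \frac c{m+1}.$$

*Proof.* The divergence of $\xi$ with respect to $|s|^2e^{-\phi}$ is $\kappa+(m+1)(n-f)=(m+1)(c-f)$. So for smooth $h$ vanishing near $+\infty$,
$$(m+1)\int(f-c)h(f)|s|^2e^{-\phi}=\int h'(f)|\partial f|^2|s|^2e^{-\phi}.$$
Let $\chi$ be a nonincreasing cutoff equal to 1 on $(-\infty,c]$. Take $h=\chi$ and let $\chi\uparrow1$. The right side is nonpositive and $f$ is proper, so $s\in A_m$ and $\int f|s|^2e^{-\phi}\le c\|s\|^2$. Now take $h(f)=(f-c)\chi(f)$, and use $h'\le1$ and $|\partial f|^2\le f$. ∎

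The next lemma is known; compare [Z].

**Lemma 3.2.** *Let $G$ be a nonconstant holomorphic function with $\xi G=\kappa G$ and $\kappa$ real. Then $\kappa\ge1$. If $\kappa=1$, then $dG$ is parallel.*

*Proof.* By Lemma 3.1, $G\in L^2(e^{-f}dV)$. Also $(\Delta_g-\nabla f\cdot\nabla)G=-\kappa G$. On a complete manifold with $\operatorname{Ric}_g+\nabla^2f\ge g$, nonconstant $L^2$ eigenfunctions of this operator have eigenvalue at least 1, and their Hessian vanishes if equality holds [ChZ]. ∎

**Lemma 3.3.** *Condition $(\ast_1)$ holds if $X$ is not flat. Condition $(\ast_k)$ holds if $X$ contains a compact analytic subset $V$ of dimension $k$.*

*Proof.* Suppose that $(\ast_1)$ fails. Then every critical point is a nondegenerate minimum. Their basins under the flow of $-\nabla f$ are open, disjoint and cover $X$, so there is only one critical point $p$. The flow extends the linear coordinates at $p$ to holomorphic functions on $X$ with $\xi z_j=a_jz_j$. Lemma 3.2 gives $a_j\ge1$, while $n-\sum a_j=R(p)\ge0$. So every $a_j$ equals 1, the $dz_j$ form a parallel coframe, and $X$ is flat.

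Suppose that $(\ast_k)$ fails. Choose a regular value $c$ with $V\subset\{f<c\}$. A $C^2$-small Morse perturbation of $f$ on $\{f\le c\}$ has all indices at most $2k-2$. Hence $H^{2k}(\{f\le c\};\mathbb R)=0$. This contradicts $\int_V\omega^k>0$. ∎

**Proposition 3.4.** *Fix a critical point $p$ and linear coordinates there. Put $\ell(x)=f(p)+\langle a,x\rangle$. There is a measurable function $\eta:\mathbb R^n_+\to[0,1]$ such that:*

1. *$\ell_*(\eta\,dx)=f_*(dV)$;*
2. *$\int|x|e^{-\ell}\eta\,dx\le n\Theta$;*
3. *every point of $\operatorname{supp}(\eta\,dx)$ is a limit of points $\alpha/m$, where $\alpha$ is the leading exponent at $p$ of an eigensection of $-mK_X$.*

*Proof.* Take $E_m$ to be $\mathbb T$-invariant. In each weight space, choose an orthonormal basis with distinct leading exponents. A monomial determines the weight, so together these form an orthonormal basis $(s_\alpha)$ of eigensections with distinct leading exponents.

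The extremal function of $\phi^{(m)}$ at $p$ is $\mathbb T$-invariant by uniqueness. By Lemma 3.2 it equals 1. Lemma 2.3(a),(c) now gives
$$\int\frac{\sum_\alpha(|\alpha|/m)|s_\alpha|^2}{1+B_m}\,e^{-\phi^{(m)}}\le n\int e^{-\phi^{(m)}}\le n\Theta.\tag{3.3}$$

On $X\times\mathbb R^n_+$ consider the measures
$$\Pi_m=m^{-n}\sum_\alpha\big(|s_\alpha|^2e^{-\phi}\big)\otimes\delta_{\alpha/m}.$$
By (2.2), $m^{-n}B_me^{-f}\to1$ locally uniformly, and the first marginal of $\Pi_m$ tends to $dV$. So for compact $K\subset X$, (3.3) yields
$$\int_{K\times\mathbb R^n_+}|x|e^{-f}\,d\Pi_m\le n\Theta+o(1).$$
In particular, no mass over $K$ escapes to $|x|=\infty$. A subsequential vague limit $\Pi$ therefore has first marginal $dV$ and satisfies $\int|x|e^{-f}d\Pi\le n\Theta$.

The second marginal of $\Pi_m$ is at most $m^{-n}\sum_{\alpha\in\mathbb N^n}\delta_{\alpha/m}$. So the second marginal of $\Pi$ is $\eta\,dx$ with $0\le\eta\le1$, and property 3 holds.

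By (3.2), the constant $c$ of Lemma 3.1 for $s_\alpha$ is $(m\ell(\alpha/m)+n)/(m+1)$. Hence for every bounded $Q\subset\mathbb R^n_+$,
$$\int_{X\times Q}(f-\ell)^2\,d\Pi_m=O(1/m).$$
Thus $f=\ell$ holds $\Pi$-almost everywhere. Properties 1 and 2 follow. ∎

**Proof of the inequality.** Choose $p$ with $a_1,\dots,a_k\le0$. Let $\rho_j=1-a_j$ be the Ricci eigenvalues at $p$, and set
$$U(x)=1+\ell(x)-|x|=1+\sum_j\rho_j(1-x_j).$$
By Proposition 3.4 and (3.1),
$$\int e^{-\ell}\eta\,dx=\Theta,\qquad\int\ell e^{-\ell}\eta\,dx=n\Theta\ge\int|x|e^{-\ell}\eta\,dx.$$
Put $\gamma_j(u)=u_+^je^{-u}/j!$. Since $e^{-\ell}=e^{1-U}e^{-|x|}$, we obtain
$$\Theta\le\int Ue^{-\ell}\eta\,dx\le\int U_+e^{-\ell}\,dx=e\,\mathbb E\,\gamma_1(U).\tag{3.4}$$
In the expectation, the $x_j$ are independent standard exponential random variables.

For $\rho\ge1$, the variable $\rho x_j$ has the same law as $x_j+Y$. Here $Y$ is independent of $x_j$, equals 0 with probability $1/\rho$, and is otherwise exponential with mean $\rho$. This follows from the identity of Laplace transforms
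$$\frac1{1+\rho t}=\frac1{1+t}\Big(\frac1\rho+\frac{1-1/\rho}{1+\rho t}\Big).$$
Apply this for $j\le k$. Then $U$ has the law of $W-x_1-\dots-x_k$, where
$$W=1+\sum_j\rho_j-\sum_{j\le k}Y_j-\sum_{j>k}\rho_jx_j$$
and all the $x_j$ and $Y_j$ are independent.

We have $\int_0^\infty\gamma_j(u-t)e^{-t}dt=\gamma_{j+1}(u)$, and $\gamma_{k+1}$ has its unique maximum at $k+1$. Therefore
$$\Theta\le e\,\mathbb E\,\gamma_{k+1}(W)\le e\,\gamma_{k+1}(k+1)=\Theta_k.\qquad∎\tag{3.5}$$

## 4. Equality in Theorem A

The product $\mathbb P^k\times\mathbb C^{n-k}$ attains equality. Conversely, assume $(\ast_k)$ and $\Theta=\Theta_k$. Put $r=n-k$.

Equality in (3.5) makes $W$ almost surely constant. So $\rho_j=1$ for $j\le k$ and $\rho_j=0$ for $j>k$. Then $U=k+1-|x'|$, and equality in (3.4) determines $\eta$:
$$a=(\underbrace{0,\dots,0}_k,\underbrace{1,\dots,1}_r),\qquad \ell=k+|x''|,\qquad\eta=\mathbf 1_{\{|x'|<k+1\}}\ \text{ a.e.}\tag{4.1}$$

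The component $Z$ of the critical set through $p$ is thus a compact complex $k$-fold of local minima, on which $f=k$. The weights $a_j$ are constant along $Z$. So (4.1) holds at every point of $Z$, in any linear coordinates ordered in this way.

If $r=0$, then $X=Z$ is Kähler–Einstein with $(-K_X)^n=(n+1)^n$, and we go directly to the last paragraph of Step 3. Assume $r\ge1$.

**Step 1: $Z$ is the whole critical set.** A proper Morse–Bott function that is bounded below and has even indices has only one component of local minima, because components of its sublevel sets never merge.

Suppose there are critical points outside $Z$. Let $q$ be one at which $f$ is smallest. Take linear coordinates $y$ at $q$, with weights $b_j$. Since $q$ is not a local minimum, we may assume $b_1<0$.

Consider a gradient trajectory that approaches $q$ along the $y_1$-axis. In the downward direction it accumulates at critical points below the level $f(q)$. These lie in $Z$, so the trajectory converges to a point of $Z$, which we now call $p$. After a linear change of $z''$, the trajectory lies on the $z_n$-axis near $p$.

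Let $s$ be an eigensection of $-mK_X$ with leading exponent $\alpha$ at $p$. By (3.2) at $p$ and at $q$, every monomial $y^\beta$ of $s$ at $q$ satisfies
$$\langle b,\beta\rangle=|\alpha''|-mr+m\sum_j b_j.$$
As $b_1<0$, this gives $\beta_2+\dots+\beta_n\ge|\alpha''|/C-m$, with $C>0$ independent of $s$ and $m$. So $s$ vanishes to at least this order along the $y_1$-axis.

The flow of $\nabla f$ preserves $s$ up to a scalar. Hence $s$ vanishes to at least this order along the whole trajectory. By the identity theorem, the same holds along the $z_n$-axis near $p$. Therefore
$$\alpha_1+\dots+\alpha_{n-1}\ge|\alpha''|/C-m.$$
By Proposition 3.4(3), $x_1+\dots+x_{n-1}\ge|x''|/C-1$ on $\operatorname{supp}(\eta\,dx)$. But by (4.1), this support contains $(0,\dots,0,t)$ for all $t>0$. This is a contradiction.

**Step 2: $X\cong Z\times\mathbb C^r$.** Transition maps between linear charts along $Z$ commute with $\xi=\sum_{j>k}z_j\partial_j$. So they have the form $(z',z'')\mapsto(u(z'),A(z')z'')$. By Step 1, every point of $X$ flows down to $Z$. Extending the charts by the flow identifies $X$ with the total space of the normal bundle $N$ of $Z$, with $\xi$ as the Euler field.

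Let $L=-K_X|_Z$, which is ample. Let $H=\mathcal O(1)$ on the bundle $\mathbb P(N)$ of lines in $N$. For each $t>0$, the Kähler quotient $\{f=k+t\}/S^1$ is $\mathbb P(N)$. By the Duistermaat–Heckman theorem [DH], its Kähler class is $2\pi(L+tH)$, and $f_*dV$ has density $(L+tH)^{n-1}/(n-1)!$ at $k+t$. Proposition 3.4(1) and (4.1) give
$$\frac{(L+tH)^{n-1}}{(n-1)!}=\frac{(k+1)^k}{k!}\,\frac{t^{r-1}}{(r-1)!}.$$
Comparing the coefficients of $t^{r-1}$ and $t^r$ yields
$$L^k=(k+1)^k,\qquad c_1(N^*)\cdot L^{k-1}=0.$$

Letting $t\to\infty$ shows that $H$ is nef, that is, $N^*$ is nef. So $\det N^*$ is nef and has degree zero against $L$. It is therefore numerically trivial. It follows that $-K_Z=L+\det N^*$ is ample. In particular, $Z$ is simply connected and $H^1(Z,\mathcal O)=0$.

A nef bundle with numerically trivial determinant has a filtration by subbundles with Hermitian flat quotients [DPS, Theorem 1.18]. On $Z$ these quotients are trivial and the extensions split. Hence $N$ is trivial.

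**Step 3: the metric.** The fibre coordinates $w_1,\dots,w_r$ satisfy $\xi w_j=w_j$. By Lemma 3.2 the $dw_j$ are parallel. So $X$ is holomorphically isometric to the product of $Z=\{w=0\}$ and flat $\mathbb C^r$. Since $f$ is constant on $Z$, the factor $Z$ is Kähler–Einstein, and $(-K_Z)^k=(k+1)^k$.

Fujita's theorem [F] gives $Z\cong\mathbb P^k$. The metric is Fubini–Study by the Bando–Mabuchi uniqueness theorem. This completes the proof of Theorem A. ∎

## 5. An entropy bound without symmetry

Return to the setting of Section 2. Let $V\subset\Omega$ be a compact irreducible analytic subset of dimension $k\ge1$. Holomorphic functions on $\Omega$ are constant on $V$. Hence $D_p$, admissibility and the extremal measures are *the same for all $p\in V$*. Let $\sigma$ be the extremal measure of $\phi$ at these points.

**Theorem 5.1.** *Let $\chi:\Omega\to[0,1]$ be continuous with compact support, and suppose $M=\int\chi^2d\sigma>0$. Define $\varrho$ by $\varrho\,dV=\chi^2\sigma/M$. Then*
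$$-\int\varrho\log\varrho\,dV\le\frac nM+\log\Theta_k .$$

We need two lemmas and a proposition.

**Lemma 5.2.** *Let $P$ be a bounded, compactly supported probability density on $\mathbb R^n_+$. Suppose that for each $x''$ and each $\theta\in\mathbb R^k_+$ with $|\theta|=1$, there is $b\ge0$ such that $t\mapsto P(t\theta,x'')$ is nondecreasing on $(0,b)$ and zero on $(b,\infty)$. Then*
$$-\int P\log P\,dx-\int|x|P\,dx\le\log\Theta_k.$$

*Proof.* Write $x'=t\theta$ and $y=t^k/k!$. Then $dx'=dy\,d\theta$, where $d\theta$ is the uniform probability measure on the simplex. Factor $P=P_0(\theta,x'')\,h(y\mid\theta,x'')$ into a marginal and a conditional density. The left side equals
$$-\int P_0\log\frac{P_0}{e^{-|x''|}}\,d\theta\,dx''+\int P_0\Big[-\int h\log h\,dy-\int t\,h\,dy\Big]d\theta\,dx''.$$
The first term is nonpositive by Jensen's inequality.

The density $h$ is supported in $[0,b^k/k!]$, so $-\int h\log h\,dy\le\log(b^k/k!)$. Both $h$ and $t$ are nondecreasing in $y$ on this interval. By Chebyshev's integral inequality, $\int t\,h\,dy$ is at least the average of $t$ there, which is $kb/(k+1)$. So the bracket is at most
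$$\log\frac{b^k}{k!}-\frac{kb}{k+1}.$$
This is largest at $b=k+1$, where it equals $\log\Theta_k$. ∎

**Lemma 5.3.** *Let $\mathcal F$ be a filtration of $E_m$. There are a point $p\in V$, coordinates at $p$, a set $\Gamma\subset\mathbb N^n$, and an adapted basis $(s_\alpha)_{\alpha\in\Gamma}$ with weights $\lambda_\alpha$, such that $s_\alpha$ has leading exponent $\alpha$ and*
$$\alpha\in\Gamma,\ j\le k,\ \alpha_j>0\quad\Longrightarrow\quad\alpha-e_j\in\Gamma\ \text{ and }\ \lambda_{\alpha-e_j}\ge\lambda_\alpha.\tag{5.1}$$

*Proof.* Near a smooth point of $V$, choose a frame and a coordinate polydisc in which $V=\{z''=0\}$. At points $p$ of $V$ in this polydisc, use the translated coordinates.

For a subspace $E\subset E_m$, let $\Gamma_p(E)$ be the set of leading exponents at $p$ of its nonzero elements. It has $\dim E$ members. Let $J_\alpha$ be the vector of functions on $V$ obtained by applying $\partial^\alpha$ to a basis of $E$ and restricting to $V$. Then $\alpha\in\Gamma_p(E)$ exactly when $J_\alpha(p)$ is not in the span of the $J_\beta(p)$ with $\beta<\alpha$.

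Finitely many of the $J_\alpha$ already have full rank. So for $p$ outside a proper analytic subset, the complement of $\Gamma_p(E)$ consists of those $\alpha$ for which there is a relation
$$J_\alpha=\sum_{\beta<\alpha}c_\beta J_\beta$$
with meromorphic coefficients $c_\beta(z')$. Differentiating such a relation in $z_j$, for $j\le k$, gives one for $\alpha+e_j$. Hence for such $p$, the set $\Gamma_p(E)$ is closed under decreasing any of the first $k$ coordinates.

Choose $p$ with this property for each of the finitely many spaces $\mathcal F^c$. Put $\Gamma=\Gamma_p(E_m)$ and $\lambda_\alpha=\max\{c:\alpha\in\Gamma_p(\mathcal F^c)\}$. Choose $s_\alpha\in\mathcal F^{\lambda_\alpha}$ with leading exponent $\alpha$. This basis is adapted, by counting dimensions, and (5.1) holds. ∎

**Proposition 5.4.** *The space $E_m$ has an admissible filtration with*
$$S(\lambda):=\sum_je^{-\lambda_j}\le m^n\,\Theta_k\,e^{n/m}.$$

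*Proof.* Assume $E_m\neq0$. By compactness of $V\times\mathbb P(E_m)$, there is $\Lambda$ with $\operatorname{ord}_ps\le m\Lambda$ for all $p\in V$ and all nonzero $s\in E_m$. Let $S_0>0$ be the infimum of $S$ over admissible filtrations with weights in $[0,\Lambda]$. Such filtrations exist by Lemma 2.3(a).

Given $\varepsilon\in(0,1)$, choose one with $S(\lambda)\le S_0+\varepsilon^2$, and apply Lemma 5.3 to it. The resulting basis is also adapted to the order of vanishing at $p$. By Lemma 2.3(a),(b), the weights $(1-\varepsilon)\lambda_\alpha+\varepsilon|\alpha|/m$ are admissible. They also lie in $[0,\Lambda]$. Taylor's formula gives
$$S_0\le S(\lambda)+\varepsilon\sum_\alpha e^{-\lambda_\alpha}\Big(\lambda_\alpha-\frac{|\alpha|}m\Big)+\frac{\varepsilon^2}2\Lambda^2\dim E_m.$$
Put $P_\alpha=e^{-\lambda_\alpha}/S(\lambda)$. Then $\sum P_\alpha|\alpha|/m\le\sum P_\alpha\lambda_\alpha+C\varepsilon$, where $C$ is independent of $\varepsilon$. Hence
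$$\begin{aligned}\log\frac{S(\lambda)}{m^n}&=-\sum P_\alpha\log(m^nP_\alpha)-\sum P_\alpha\lambda_\alpha\\&\le-\sum P_\alpha\log(m^nP_\alpha)-\sum P_\alpha\frac{|\alpha|}m+C\varepsilon.\end{aligned}$$

Define $P(x)=m^nP_{\lfloor mx\rfloor}$ if $\lfloor mx\rfloor\in\Gamma$, and $P(x)=0$ otherwise. By (5.1), $P$ satisfies the hypothesis of Lemma 5.2. Moreover,
$$\int P\log P\,dx=\sum P_\alpha\log(m^nP_\alpha),\qquad\int|x|P\,dx=\sum P_\alpha\frac{|\alpha|}m+\frac n{2m}.$$
So $\log(S(\lambda)/m^n)\le\log\Theta_k+n/(2m)+C\varepsilon$. Now take $\varepsilon$ small. ∎

**Proof of Theorem 5.1.** We first show that the densities of $\sigma_m$ converge locally uniformly to that of $\sigma$. Let $G_m$ and $G$ be the extremal functions of $\phi^{(m)}$ and $\phi$, with squared norms $I_m$ and $I$. Since $\phi^{(m)}\ge\phi$, we have $I_m\le I$. So the $G_m$ form a normal family. By Fatou's lemma, any limit has squared $\phi$-norm at most $I$. It equals 1 on $V$, so it is $G$. Hence $G_m\to G$ locally uniformly, and $I_m\to I$ by Fatou's lemma again.

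Take an orthonormal basis adapted to the filtration of Proposition 5.4. Let $\psi_m$ be the function in Lemma 2.3(c). By convexity of the exponential,
$$e^{-\psi_m}\le\frac{1+\sum_je^{-\lambda_j}|s_j|^2}{1+B_m}.$$
On $K=\operatorname{supp}\chi$, (2.2) gives $dV/(1+B_m)=(1+o(1))m^{-n}e^{-\phi}$. Thus
$$\int_Ke^{-\psi_m}dV\le(1+o(1))\,m^{-n}\Big(\int_\Omega e^{-\phi}+S(\lambda)\Big)\le\Theta_k+o(1).$$

Define $M_m$ and $\varrho_m$ from $\sigma_m$ as $M$ and $\varrho$ were defined from $\sigma$. Jensen's inequality and Lemma 2.3(c) give
$$-\int\varrho_m\log\varrho_m\,dV\le\int\psi_m\varrho_m\,dV+\log\int_Ke^{-\psi_m}dV\le\frac n{M_m}+\log\Theta_k+o(1).$$
Finally, $M_m\to M$ and $\varrho_m\to\varrho$ uniformly on $K$. ∎

## 6. The Kähler–Ricci flow

### Proof of Theorem B

Rescale so that $T=1$, and put $\vartheta=\Phi^*\omega_Y$. As usual, $\omega_Y$ is locally the restriction of a smooth Kähler form under an embedding of $Y$ into a ball. Constants $C$ below are independent of $t$.

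**Step 1: $\vartheta\le C\omega_t$.** This is the standard parabolic Schwarz estimate; we recall the proof. Choose a volume form $\Psi$ with Ricci form $\omega_0-\vartheta$. Then
$$\omega_t=(1-t)\omega_0+t\vartheta+i\partial\bar\partial\varphi,\qquad\dot\varphi=\log(\omega_t^n/\Psi),\qquad\varphi|_{t=0}=0.$$
The scalar curvature is bounded below along the flow, so $\ddot\varphi=-R\le C$. Hence $u=(1-t)\dot\varphi+\varphi+nt$ is bounded above. Direct calculation gives $(\partial_t-\Delta)u=\operatorname{tr}_{\omega_t}\vartheta$.

The parabolic Chern–Lu inequality [ST], applied in finitely many local embeddings of $Y$, gives
$$(\partial_t-\Delta)\log\operatorname{tr}_{\omega_t}\vartheta\le C\operatorname{tr}_{\omega_t}\vartheta$$
wherever the trace is positive. The maximum principle for $\log\operatorname{tr}_{\omega_t}\vartheta-(C+1)u$ proves the claim.

**Step 2: localization.** Let $V$ be a $k$-dimensional irreducible component of a fibre $\Phi^{-1}(y)$. Embed a neighbourhood of $y$ as a closed analytic subset of a ball of radius 2. We arrange that $y$ maps to the origin and that $\omega_Y$ has a smooth strictly plurisubharmonic potential on the ball. Let $w=(w_1,\dots,w_l)$ be the composition of $\Phi$ with this embedding. If $Y$ is a point, take $w=0$.

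Let $\Omega$ be the component of $\{|w|<1\}$ containing $V$. It carries the complete Kähler metric $\omega_0-i\partial\bar\partial\log(1-|w|^2)$.

Fix $t<1$ and put $\omega=\omega_t/(1-t)$. From now on $dV$, $\Delta$, $R$ and norms refer to $\omega$. The form $\omega-\vartheta/(1-t)$ represents $2\pi c_1(X)$, so it is the curvature of a smooth metric on $-K_X$. Also, $\vartheta$ has a bounded potential on $\Omega$. Hence $\omega=i\partial\bar\partial\phi$ on $\Omega$ for a volume form $e^{-\phi}$ of finite mass. Let $G$ and $\sigma$ be its extremal function and extremal measure along $V$.

By Step 1, $\sum_j|\partial w_j|^2\le C(1-t)$ on $\Omega$. For $F\in A_0$ we have
$$\langle\bar w_jG,F\rangle=\langle G,w_jF\rangle=0,$$
because $w_jF$ vanishes on $V$. So (2.1) applies to $\bar w_jG$ and gives
$$\int|w|^2d\sigma\le\int\sum_j|\partial w_j|^2\,d\sigma\le C(1-t).$$

Let $\chi=\chi_0(w)$, where $\chi_0$ is a fixed smooth cutoff with values in $[0,1]$, compactly supported in the unit ball and equal to 1 on the half ball. Since $w$ is holomorphic, we get
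$$M=\int\chi^2d\sigma\ge1-C(1-t),\qquad|\partial\chi|^2+|\Delta\chi^2|\le C(1-t).\tag{6.1}$$

**Step 3: the test function.** Write $\sigma=h\,dV$. For $t$ close to 1, put $v=\chi\sqrt{h/M}$, extended by zero to $X$. The function $\sqrt h$ is $|G|$ times a smooth positive function, so $v$ is Lipschitz. Also $\int v^2dV=1$.

Off the zeros of $G$ we have $i\partial\bar\partial\log h=\operatorname{Ric}-\omega$. Hence, almost everywhere,
$$|\partial h|^2/h+Rh=\Delta h+nh.$$
Since $h$ is smooth, integration by parts gives
$$\begin{aligned}M\int\big(4|\partial v|^2+Rv^2\big)dV&=\int\Big(4|\partial\chi|^2h+2\operatorname{Re}\langle\partial\chi^2,\partial h\rangle+\chi^2(\Delta h+nh)\Big)dV\\&=nM+\int\big(4|\partial\chi|^2-\Delta\chi^2\big)d\sigma.\end{aligned}$$
Combining this with (6.1) and Theorem 5.1, we obtain
$$\mu\big(\omega_t/(1-t)\big)\le n+C(1-t)+\frac nM+\log\Theta_k-2n\le\log\Theta_k+C'(1-t).$$
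Let $t\to1$. With Perelman's monotonicity, this proves the inequality.

**Step 4: equality.** If $\mu(\omega_0)=\log\Theta_k$, then $\mu(\omega_t/(1-t))$ is constant. By the equality case of Perelman's formula [P], $\omega_0$ is a compact shrinker with $\log\Theta=\mu(\omega_0)$. Theorem A gives $\Theta_k=\Theta\le\Theta_n$. So $k=n$ and $\omega_0$ is Fubini–Study.

**Step 5: sharpness.** We use three standard facts:

- $\mu$ is additive on products, by tensorization of logarithmic Sobolev inequalities;
- $\mu(\omega/\tau)\to0$ as $\tau\to0$ [P];
- the Fubini–Study metric $\omega_{\mathbb P^j}\in2\pi c_1$ has $\mu=\nu=\log\Theta_j$ [CHI, CN].

For $k=n$, the last fact gives sharpness. For $k<n$, consider $\omega_{\mathbb P^k}+A\,\omega_{\mathbb P^{n-k}}$ on $\mathbb P^k\times\mathbb P^{n-k}$, with $A>1$. Its flow has $T=1$ and contracts the first factor. Its $\mu$-entropy tends to $\log\Theta_k$ as $A\to\infty$. ∎

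### Proof of Corollary C

Part 1 is Theorem B with $T=1$ and $Y$ a point.

For part 2, run the flow from $\omega$. By [TZ], the maximal time $T$ is the supremum of those $t$ for which $[\omega]-2\pi tc_1(X)$ is a Kähler class.

If $T=\infty$, then $c_1(X)\cdot[\omega]^{n-1}\le0$, so $\int R\,dV\le0$. Constant test functions give
$$\mu(\omega/\tau)\le\log\Big(\tau^{-n}\int dV\Big)-2n.$$
Hence $\nu(\omega)=-\infty$.

If $T<\infty$, then (S) holds with $Y$ normal and $\Phi$ surjective with connected fibres. Some fibre has dimension $k\ge1$, since otherwise $\Phi$ would be an isomorphism and the limiting class would be Kähler. Theorem B gives
$$\nu(\omega)\le\mu(\omega/T)\le\log\Theta_k\le\log(2/e).$$
Equality throughout forces $k=n=1$ and $\omega$ round.

For sharpness when $n\ge2$, let $\omega_A=\omega_{\mathbb P^1}+A\,\omega_{\mathbb P^{n-1}}$. Then
$$\mu(\omega_A/\tau)=\mu(\omega_{\mathbb P^1}/\tau)+\mu(A\,\omega_{\mathbb P^{n-1}}/\tau).$$
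The first term is at least $\log(2/e)$. It tends to $+\infty$ as $\tau\to\infty$, because $\mathbb P^1$ has positive scalar curvature. The second term is at least $\log\Theta_{n-1}$. It tends to 0 as $A\to\infty$, uniformly for bounded $\tau$. Hence $\nu(\omega_A)\to\log(2/e)$.

Finally, [CHI] gives $e^{\nu(S^d)}=\big(\frac{d-1}{2\pi e}\big)^{d/2}\operatorname{vol}(S^d)$. So $\nu(S^2)=\log(2/e)$, and for $d\ge2$,
$$\nu(S^{d+2})-\nu(S^d)=\frac d2\log\frac{d+1}{d-1}-1>0.$$
Thus $\log(2/e)<\nu(S^{2n})$ for $n\ge2$. ∎
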